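\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\mO}{\mathcal O}
\newcommand{\mX}{\mathcal X}
\newcommand{\mI}{\mathcal I}
\newcommand{\mL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\bC}{\mathbf C}
\newcommand{\cX}{\mathring X}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\lambda}

\title{$\varphi$-rationality of Schubert varieties in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

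\begin{document}

\begin{abstract}
We prove that all Schubert varieties in the Witt vector affine Grassmannian and affine flag varieties of a split reductive group are $\varphi$-rational, and in particular Cohen--Macaulay as perfect schemes. This settles a conjecture of Cass and Louren\c co for these groups. As a result, we determine the simple equivariant perverse $\bF_p$-sheaves on the affine Grassmannian and their convolutions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Singularities of Schubert varieties}

\subsubsection{}
Let $k$ be an algebraically closed field of characteristic $p$, and let $F$ be a finite extension of $W(k)[1/p]$, with ring of integers $\mO$. Zhu \cite[Theorems 0.1 and 1.4]{Zh} proved that the affine Grassmannian of a reductive group over $\mO$ is exhausted by perfections of proper algebraic spaces, which one can take to be finite unions of Schubert varieties. Bhatt and Scholze \cite{BS} improved ``proper algebraic spaces'' to ``projective varieties''. Both results extend to affine flag varieties.

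In equal characteristic one also knows the singularities. After seminormalization, Schubert varieties are normal, Cohen--Macaulay and globally $F$-regular \cite{Fa,PR,Ca,FHLR,CL}. The proofs take place on a preferred model of finite type. In mixed characteristic the moduli problem only gives the perfection, so one needs a property that is intrinsic to perfect schemes.

\subsubsection{}
Such a property was studied by Cass and Louren\c co \cite{CL}. Let $X$ be the perfection of a variety, with Frobenius $\varphi$. It is \emph{Cohen--Macaulay} if every local ring $(R,\mathfrak m)$ of $X$ satisfies $H^i_{\mathfrak m}(R)=0$ for $i<\dim R$. It is \emph{$\varphi$-rational} if moreover $H^{\dim R}_{\mathfrak m}(R)$ is a simple $R[\varphi]$-module. By \cite[Theorem 1.1]{CL} (see also \cite{BBLSZ}), the first property means that $\bF_p[\dim X]$ is a perverse sheaf, and the second that it is a simple perverse sheaf.

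Cass and Louren\c co conjectured that all Schubert varieties in mixed characteristic are $\varphi$-rational \cite[Conjecture 1.3]{CL}. They proved this for Schubert varieties so small that the parahoric group acts through its reduction modulo $p$ \cite[Theorem 1.4]{CL}. Our main theorem has no condition on the Schubert variety, on $p$ or on $F$.

\begin{thm}\label{main}
Let $G$ be a connected reductive group over $F$ such that every simple factor of $G_{\mathrm{ad}}$ is the Weil restriction of a split group. Let $\mathcal G$ be a parahoric model of $G$. Then every Schubert variety in $LG/L^+\mathcal G$ is $\varphi$-rational.

In particular, for every reductive group scheme over $\mO$, the affine Grassmannian is the union of the perfectly projective, Cohen--Macaulay, $\varphi$-rational schemes $\Gr_{\le\mu}$.
\end{thm}

Over a finite extension of $\mathbb Q_p$, the theorem applies, after passing to $k=\overline{\bF}_p$, to all unramified groups, their inner forms, and Weil restrictions of these. The conjecture in \cite{CL} also includes the ramified outer forms of types $A$, $D$ and $E_6$. We do not prove it for those groups, because the family constructed in \S\ref{fam} requires a reductive model.

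\subsubsection{}
The proof does not use a Frobenius splitting. By convolution, a counterexample of minimal codimension gives a non-zero map $\eta:\Delta_\la\to\Delta_\mu$ between standard sheaves on the affine Grassmannian $\Gr$, with $\la<\mu$ dominant. On the full affine flag variety $\Fl$ such maps are easy to control. There, standard sheaves have a simple socle, and so the space of maps between two of them has dimension at most one. This is Verma's argument for Verma modules (see \cite[\S4.2]{Hu}). However, there is no evident way to lift $\eta$ to the standard sheaves on $\Fl$.

We therefore put the flag at a second point, away from $\eta$. The algebras
\[
\mO[t]/(t(t-[r])-\varpi),\qquad r\in k,
\]
degenerate from $\mO\times\mO$ to $\mO[\sqrt\varpi]$. They give a family of perfect ind-schemes in which $\Gr\times\Fl$ degenerates to the affine flag variety over $F(\sqrt\varpi)$. In this family $\eta$ can be moved from the first factor to the second, where Verma's argument rules it out.

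The family is modelled on those of Beilinson--Drinfeld \cite{BD} and Gaitsgory \cite{Ga}. Families of perfect affine flag varieties in which the local field varies were used earlier by Bando \cite{Ba}. Our main external input is the Artin vanishing theorem for $\bF_p$-sheaves of \cite{BBLSZ}.

\subsection{Consequences}
The first consequence concerns models of finite type.

\begin{cor}\label{cor:model}
Let $X_0$ be a variety whose perfection is a Schubert variety as in Theorem \ref{main}, and let $(R,\mathfrak m)$ be a local ring of $X_0$, of dimension $d$. Then Frobenius is nilpotent on $H^i_{\mathfrak m}(R)$ for $i<d$, and on the tight closure of $0$ in $H^d_{\mathfrak m}(R)$.
\end{cor}

Thus the Cohen--Macaulay property asked for in \cite[Appendix B, Conjecture III]{Zh} holds up to Frobenius-nilpotent classes. We make no assertion about that conjecture in its literal form.

The second consequence concerns sheaves. In equal characteristic, part (2) is due to Cass \cite[Theorems 1.1 and 1.2]{Ca}.

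\begin{cor}\label{cor:sheaves}
Let $G$ be a reductive group scheme over $\mO$.
\begin{enumerate}
\item On $\Fl$, the composition factors of the standard $\bF_p$-sheaf $\Delta_w$ are the sheaves $\IC_v$ with $v\le w$, each occurring once.
\item The category $\mathrm P_{L^+G}(\Gr,\bF_p)$ is stable under convolution. Its simple objects are the shifted constant sheaves $\IC_\mu$ on $\Gr_{\le\mu}$, and $\IC_\la\star\IC_\mu\simeq\IC_{\la+\mu}$. Total cohomology is exact and faithful on this category.
\end{enumerate}
\end{cor}

\subsection{Plan of the paper}
In \S\ref{std} we reduce Theorem \ref{main} to a vanishing statement, Proposition \ref{key}. This is proved in \S\ref{fam}. The corollaries are proved in \S\ref{app}. Appendix \ref{gen} contains the facts about perverse $\bF_p$-sheaves that we use.

\subsection{Notations}
All schemes are perfect, and $\bA^n$, $\bP^1$, $G/B$ denote perfections. For a perfect $k$-algebra $R$ we put $W_\mO(R)=W(R)\otimes_{W(k)}\mO$, and $[\,\cdot\,]$ is the Teichm\"uller map. We fix a uniformizer $\varpi$ of $\mO$.

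Complexes of sheaves are bounded and constructible, with coefficients in $\bF_p$, and all functors are derived. On an ind-scheme they are supported on a closed subscheme perfectly of finite type. For $Y$ locally closed, $\one_Y$ is the constant sheaf on $Y$ extended by zero.

For $G$ split and simply connected we fix $T\subset B=TU\subset G$ over $\mO$, and root homomorphisms $x_\alpha$. Let $K=L^+G$, and let $I\subset K$ be the Iwahori subgroup given by $B$. Let $\pi:\Fl=LG/I\to\Gr=LG/K$ be the projection. Let $W$ be the affine Weyl group, $W_0$ the finite Weyl group, and $w_0$ the longest element of $W_0$. For a simple reflection $s\in W$, $P_s\supset I$ is the minimal parahoric.

We write $\cX_v\subset X_v$ for an $I$-orbit and its closure. In $\Fl$ the index $v$ lies in $W$. In $\Gr$ it lies in $W/W_0$, which we identify with the coweight lattice. For $\mu$ dominant, $\cX_\mu$ is the $L^+U$-orbit of $\varpi^\mu$, and $X_\mu=\Gr_{\le\mu}$ has even dimension $d_\mu=\langle2\rho,\mu\rangle$. The longest element of $W_0\varpi^\mu W_0$ is $w_\mu=\varpi^\mu w_0$. It has length $d_\mu+\ell(w_0)$, and $X_{w_\mu}=\pi^{-1}(X_\mu)$.

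\section{Standard sheaves}\label{std}
In this section we deduce Theorem \ref{main} from a statement about maps between standard sheaves on $\Gr$.

\subsection{First reductions}
A Schubert variety can be translated into the neutral component by an element of length zero. It is then the bijective image of a Schubert variety for $G_{\mathrm{sc}}$, and hence isomorphic to it \cite[Corollary A.16]{Zh}. So we may assume $G=\prod_i\operatorname{Res}_{F_i/F}G_i$, with each $G_i$ split and simply connected over $F_i$.

We write the proof as if all $F_i$ were equal to $F$. In general one reads $\mO$ as $\prod_i\mO_{F_i}$ and $\varpi$ as $(\varpi_i)$, and lets each $x_\alpha$ take its argument in the appropriate factor. The flag varieties and families below are then the (fibre) products of those for the $G_i$, and the arguments are unchanged.

The map from $\Fl$ to a partial affine flag variety is a bundle of flag varieties. Shifted pullback along it is t-exact by Theorem \ref{quoted}(1), and it kills no non-zero object. Thus it is enough to treat $\Fl$.

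\subsection{Convolution with a simple reflection}

\subsubsection{}\label{basic}
On $\Fl$ or $\Gr$, put
\[
\Delta_v=\one_{\cX_v}[\dim X_v],\qquad \bC_v=\one_{X_v}[\dim X_v],\qquad Q_v={}^pH^0(\bC_v),
\]
and let $\IC_v$ be the simple perverse sheaf on $X_v$ that agrees with $\Delta_v$ on $\cX_v$. The cell $\cX_v$ is an affine space, so $\Delta_v$ is perverse by Theorem \ref{quoted}. By adjunction it has no non-zero quotient supported on the boundary. Hence every non-zero quotient of $\Delta_v$ has support $X_v$ and maps onto $\IC_v$. The sheaf $Q_v$ is such a quotient, since the boundary has smaller dimension.

By Corollary \ref{inv}(2), subquotients of $\Delta_v$ are constant along the cells. So $\IC_v$ occurs once in $\Delta_v$, and the other composition factors have the form $\IC_{v'}$ with $v'<v$.

\subsubsection{}
Let $s$ be a simple reflection, with affine root $\alpha+n$. For $X=\Fl$ or $\Gr$, define
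\[
m_s:\bA^1\times X\to X,\quad (u,x)\mapsto x_\alpha([u]\varpi^n)\dot s\,x,\qquad L_s=m_{s!}\pr_X^*[1].
\]
On $\Fl$ we also have the functor $R_s$ and the map $\epsilon:\mathrm{id}\to R_s$ that \S\ref{loc} attaches to the $\bP^1$-bundle $\Fl\to LG/P_s$. Both $L_s$ and $R_s$ are t-exact by Theorem \ref{quoted}.

\begin{lem}\label{conv}
\begin{enumerate}
\item If $sv>v$, then $L_s\Delta_v=\Delta_{sv}$, the sheaf $L_s\IC_v$ maps onto $\IC_{sv}$, and there is a distinguished triangle $\bC_v\to L_s\bC_v\to\bC_{sv}$.
\item If $sv\le v$, then $L_s\bC_v=0$. Moreover $L_s\Delta_v\simeq\Delta_v$ if $sv<v$, and $L_s\Delta_v=0$ if $sv=v$.
\end{enumerate}
The same holds for $R_s$ on $\Fl$ with $vs$ in place of $sv$. The first map of the triangle is then $\epsilon$.
\end{lem}
\begin{proof}
Let $sv>v$. The preimage of $\cX_{sv}$ in $\bA^1\times X_v$ is $\bA^1\times\cX_v$, and $m_s$ maps it isomorphically onto $\cX_{sv}$. So $L_s\Delta_v=\Delta_{sv}$, and its quotient $L_s\IC_v$ is non-zero. The fibres of $P_s\times^IX_v\to X_{sv}$ are points or projective lines, so the direct image of the constant sheaf is constant. The complement of $\bA^1\times X_v$ in $P_s\times^IX_v$ is $X_v$. This gives the triangle.

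If $Y$ is locally closed and $P_s$-stable, then $m_s:\bA^1\times Y\to Y$ is isomorphic to the projection, and so $L_s\one_Y=0$. Part (2) follows by taking $Y=X_v$ and $Y=\cX_v\cup\cX_{sv}$. The proof for $R_s$ is the same, using $X_v\times_{LG/P_s}\Fl\to\Fl$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{}
The following proposition will be proved in \S\ref{fam}.

\begin{prop}\label{key}
If $\la<\mu$ are dominant coweights, then $\Hom(\Delta_\la,\Delta_\mu)=0$ on $\Gr$.
\end{prop}

\begin{cor}\label{nofactor}
If $\la<\mu$ are dominant, then $\IC_\la$ is not a composition factor of $\Delta_\mu$.
\end{cor}
\begin{proof}
Let $\nu$ be regular dominant. Choose a reduced word $\varpi^\nu=s_1\cdots s_n$ and put $L=L_{s_1}\cdots L_{s_n}$. For $\xi$ dominant we have $d_{\nu+\xi}=n+d_\xi$. So Lemma \ref{conv}(1) gives $L\Delta_\xi=\Delta_{\nu+\xi}$ and $L\IC_\xi\ne0$.

For arbitrary $v$, Lemma \ref{conv} shows that $L\Delta_v$ is either zero or the standard sheaf with support $P_{s_1}\cdots P_{s_n}X_v$. This set is $K$-stable, because $s\varpi^\nu<\varpi^\nu$ for every simple $s\in W_0$. Hence the support of the quotient $L\IC_v$ is $K$-stable.

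Let $N=\ker(\Delta_\mu\to\IC_\mu)$, and suppose that $\IC_\la$ occurs in $N$. Then $LN$ is a non-zero proper subobject of $\Delta_{\nu+\mu}$ with $K$-stable support. An irreducible component of this support is $X_\xi$ for some dominant $\xi<\nu+\mu$. The cell $\cX_\xi$ is open in the support, and $LN$ is constant on it. So there is a non-zero map $\Delta_\xi\to LN\subset\Delta_{\nu+\mu}$, contradicting Proposition \ref{key}.
\end{proof}

\begin{lem}\label{alcove}
For every $z\in W$ there is $y\in W$, longest in $yW_0$, with $\ell(zy)=\ell(z)+\ell(y)$.
\end{lem}
\begin{proof}
Let $\mathbf a$ be the base alcove, and let $\mathcal C$ be the Weyl chamber containing $z^{-1}\mathbf a$. Choose $y$, longest in $yW_0$, such that $y(0)$ is in the interior of $-\mathcal C$. Then $y\mathbf a\subset-\mathcal C$. The lengths add unless some wall separates $\mathbf a$ from both $z^{-1}\mathbf a$ and $y\mathbf a$. The side of such a wall not containing $\mathbf a$ is $\{\alpha>n\}$ for some root $\alpha$, and $n\ge0$ since $0\in\bar{\mathbf a}$. Then $\alpha$ would be positive on both $\mathcal C$ and $-\mathcal C$.
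\end{proof}

\subsubsection{}
We show that $Q_w$ is simple for all $w\in W$. Call $(z,w)$ \emph{bad} if $z<w$ and $\IC_z$ occurs in $Q_w$. Suppose that bad pairs exist, and choose one with $\ell(w)-\ell(z)$ minimal.

Let $zs>z$. We claim that $ws>w$ and that $(zs,ws)$ is bad. Indeed, $\IC_{zs}$ occurs in $R_s\IC_z$, and hence in $R_sQ_w$. So $R_s\bC_w\ne0$, which forces $ws>w$. In particular $zs\ne w$. By minimality, $\IC_{zs}$ does not occur in $Q_w$. The exact sequence
\[
Q_w\to R_sQ_w\to Q_{ws}
\]
then shows that it occurs in $Q_{ws}$. This proves the claim. The new bad pair is again minimal. The same argument works on the left, using $L_s$.

Apply the claim along a reduced word for the element $y$ of Lemma \ref{alcove}. We get a minimal bad pair $(zy,wy)$ with $\ell(wy)=\ell(w)+\ell(y)$. Both entries are longest in their cosets modulo $W_0$ on the right. Repeating this on the left preserves that property, and gives a bad pair $(w_\la,w_\mu)$ with $\la<\mu$ dominant.

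Now $Q_{w_\mu}=\pi^*Q_\mu[\ell(w_0)]$. By Corollary \ref{inv}(1), $\IC_\la$ occurs in $Q_\mu$, and so in $\Delta_\mu$. This contradicts Corollary \ref{nofactor}.

\subsubsection{}
It remains to show that $\bC_w$ is perverse. We use induction on the length. Suppose that $\bC_w=Q_w=\IC_w$ and that $ws>w$. The kernel of $\epsilon:\IC_w\to R_s\IC_w$ is killed by $R_s$ (Lemma \ref{ess}), and $\IC_w$ is not. So $\epsilon$ is injective, and its cone $\bC_{ws}$ is perverse. This proves Theorem \ref{main}, given Proposition \ref{key}.

\section{A degeneration to a ramified quadratic extension}\label{fam}
In this section we construct the family described in the introduction and prove Proposition \ref{key}. The group $G$ is split and simply connected.

\subsection{The family}

\subsubsection{}
Let $S=\bA^1$, with coordinate $r$, and let $S^*=S-\{0\}$. For a perfect ring $R$ over $S$, put
\[
\mO_R=W_\mO(R)[t]/(t(t-[r])-\varpi),\qquad t_1=t,\qquad t_2=t-[r].
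\]
The ring $\mO_R$ is free of rank two over $W_\mO(R)$, and $t_1t_2=\varpi$. So each $t_i$ is a non-zero-divisor. Also $\mO_R/t_i=R$.

If $r$ is a unit in $R$, Hensel's lemma gives $\mO_R=W_\mO(R)\times W_\mO(R)$. Here $t_i$ is a unit multiple of $\varpi$ in the $i$th factor and a unit in the other. If $r=0$, then $\mO_R=W_{\mO'}(R)$ with $\mO'=\mO[\sqrt\varpi]$, and $t_1=t_2=t$ is a uniformizer of $\mO'$. Objects attached to $G$ over $\mO'$ carry a prime.

Define groups over $S$ by
\begin{gather*}
\mL G(R)=G(\mO_R[1/\varpi]),\qquad \mL^+G(R)=G(\mO_R),\\
\mI(R)=\{g\in G(\mO_R)\mid g\bmod t_2\in B(R)\}.
\end{gather*}
Let $\mX=\mL G/\mI$ be the \'etale quotient. Then
\[
\mX|_{S^*}=\Gr\times\Fl\times S^*,\qquad \mX|_{r=0}=\Fl'.
\]

\begin{lem}
$\mX$ is an increasing union of closed subschemes that are perfectly proper over $S$.
\end{lem}
\begin{proof}
Since $\mX$ is a $G/B$-bundle over $\mL G/\mL^+G$, it suffices to treat the latter. As in \cite[Lemma 1.3]{Zh}, it classifies $G$-torsors on $\mO_R$ trivialized over $\mO_R[1/\varpi]$. Choose $G\subset\GL_n$ with affine quotient. Integrality of an element of $\mO_R[1/\varpi]$ is a closed condition on $\Spec R$. So the argument of \cite[Proposition 1.20]{Zh} reduces us to $G=\GL_n$.

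The $t$-stable $W_\mO(R)$-lattices $\Lambda\subset\mO_R[1/\varpi]^n$ form a closed subfunctor of $\Gr_{\GL_{2n}}\times S$, to which \cite{BS} applies. We must check that such a $\Lambda$ is projective over $\mO_R$. This is clear if $R$ is a field, because $\mO_R$ is then a product of discrete valuation rings. In general $\Lambda/\varpi$ is finitely presented over $\mO_R/\varpi$ and flat over $R$. By the fibrewise criterion for flatness, it is projective over $\mO_R/\varpi$. As $\Lambda$ is $\varpi$-adically complete and has no $\varpi$-torsion, it is projective over $\mO_R$.
\end{proof}

\subsubsection{}
The functors $R_s$ extend to $\mX$. Let $s$ have affine root $\alpha+n$. Consider the homomorphism from $\mathrm{SL}_2$ to $G$ over $\mO_R[1/\varpi]$ with root groups $u\mapsto x_{\pm\alpha}(ut_2^{\pm n})$. The images of
\[
\begin{pmatrix}[u]&-1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\ [u^{-1}]&1\end{pmatrix}
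\]
agree modulo $\mI$ when $u$ is a unit, so they define a map $\bP^1\times S\to\mX$. On each fibre it is an isomorphism onto $\{e\}\times P_s/I$ or $P'_s/I'$, where $e$ denotes the base point. Hence it is a closed embedding \cite[Corollary A.16]{Zh}, and its image is $\mI$-stable, as can be checked on geometric points. Thus
\[
\mL G\times^{\mI}(\bP^1\times S)\subset\mX\times_S\mX
\]
is a closed equivalence relation as in \S\ref{loc}. We write $R_s$ and $\bar R_s$ for the resulting functors. By base change, they restrict to the previous functors on $\Fl'$, and on the factor $\Fl$ over $S^*$.

\subsection{Maps between standard sheaves}
For $w\in W$ put
\[
D_w=\one_{\{e\}\times\cX_w\times S^*}[\ell(w)+1].
\]
For dominant $\xi$ and $\nu$ put
\[
Y_{\xi,\nu}=\cX_\xi\times\cX_{w_\nu}\times S^*\ \subset\ \bar Y_{\xi,\nu}=\cX_\xi\times\pi^{-1}(\cX_\nu)\times S^*.
\]
This open inclusion gives a map $E_{\xi,\nu}\to\bar E_{\xi,\nu}$ between the constant sheaves, shifted by the dimension and extended by zero to $\mX$. Note that $E_{0,\nu}=D_{w_\nu}$. All these subschemes are perfectly smooth, and their inclusions in $\mX$ are affine morphisms. So all these sheaves are perverse. We regard the standard sheaves $\Delta'_z$ on $\Fl'$ as sheaves on $\mX$.

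\begin{lem}\label{verma}
For $z,w\in W$, the space $\Hom(\Delta'_z,D_w)$ has dimension at most one. If $z\le w$, there are injections $\Delta'_z\to\Delta'_w\to D_w$.
\end{lem}
\begin{proof}
Let $ws>w$. Then $R_sD_w=D_{ws}$. The cone $\bar R_sD_w[1]$ of $\epsilon:D_w\to D_{ws}$ is the constant sheaf on $\{e\}\times(\cX_w\cup\cX_{ws})\times S^*$, shifted by the dimension. Now $\cX_w\cup\cX_{ws}$ is the preimage of a cell of $LG/P_s$, so it is perfectly smooth and its inclusion is affine. Hence the cone is perverse, and $\epsilon$ is injective. By Lemma \ref{ess}, $D_w$ and $D_{ws}$ have the same socle. In the same way $\Delta'_w$ injects into $R_s\Delta'_w=\Delta'_{ws}$, with cokernel killed by $R_s$.

Put $\delta=\Delta'_1$. The sheaf $D_1$ is a non-split extension of the simple sheaf $\one_S[1]$ by $\delta$. So every $D_w$ has socle $\delta$. Since no $R_s$ kills $\delta$, it does not occur in $\Delta'_z/\delta$. The image of a non-zero map $\Delta'_z\to D_w$ contains the socle, and so the map is non-zero on $\delta\subset\Delta'_z$. Thus $\Hom(\Delta'_z,D_w)$ embeds in $\Hom(\delta,D_w)=\bF_p$.

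Applying the exact functors $R_s$ to $\delta\to D_1$ gives an injection $\Delta'_w\to D_w$. For $\Delta'_z\to\Delta'_w$ we use induction on $\ell(w)$. Choose $s$ with $ws<w$. If $zs<z$, then $zs\le ws$, and we apply $R_s$ to $\Delta'_{zs}\to\Delta'_{ws}$. If $zs>z$, then $z\le ws$, and we take the composite $\Delta'_z\to\Delta'_{ws}\to\Delta'_w$.
\end{proof}

\begin{cor}\label{dies}
Let $\kappa<\nu$ be dominant. Every map $\Delta'_{w_\kappa}\to E_{0,\nu}$ has zero composite with $E_{0,\nu}\to\bar E_{0,\nu}$.
\end{cor}
\begin{proof}
The elements $v$ that are longest in $W_0v$ form a poset graded by length \cite[Theorem 2.5.5]{BB}. So one of them satisfies $w_\kappa\le v<w_\nu$ and $\ell(v)=\ell(w_\nu)-1$. By parity, $v$ is not of the form $w_\xi$. Hence $vs>v$ for some simple $s\in W_0$.

By Lemma \ref{verma}, the given map factors through $\Delta'_v$. We have $R_s\bar E_{0,\nu}=0$, because $\bar Y_{0,\nu}$ is a union of equivalence classes. By Lemma \ref{conv}(1), $R_s$ kills no non-zero quotient of $\Delta'_v$. So $\Hom(\Delta'_v,\bar E_{0,\nu})=0$.
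\end{proof}

\subsection{Proof of Proposition \ref{key}}
Suppose that $\eta:\Delta_\la\to\Delta_\mu$ is non-zero. We will construct a map contradicting Corollary \ref{dies}.

\subsubsection{}
We first fix coordinates. Order the positive roots. For $i=1,2$, $\xi$ dominant and $c=(c_{\alpha,j})\in\bA^{d_\xi}(R)$, put
\[
u_{i,\xi}(c)=\prod_{\alpha>0}x_\alpha\Big(\sum_{0\le j<\langle\alpha,\xi\rangle}[c_{\alpha,j}]t_i^j\Big).
\]
By induction on the height of roots, these elements form a set of representatives for $U(\mO_R)/t_i^\xi U(\mO_R)t_i^{-\xi}$. Define
\[
m_{i,\xi}:\bA^{d_\xi}\times\mX\to\mX,\qquad (c,x)\mapsto u_{i,\xi}(c)\,t_i^\xi\,x.
\]
Over $S^*$, the element $u_{i,\xi}(c)t_i^\xi$ runs through representatives of $\cX_\xi$ in the $i$th factor, and lies in $L^+B$ in the other factor. So we get isomorphisms
\begin{equation}\label{isos}
\bA^{d_\nu}\times\bar Y_{\xi,0}\xrightarrow{\ m_{2,\nu}\ }\bar Y_{\xi,\nu}\xleftarrow{\ m_{1,\xi}\ }\bA^{d_\xi}\times\bar Y_{0,\nu},
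\end{equation}
and likewise with $Y$ in place of $\bar Y$. At $r=0$ we get isomorphisms
\begin{equation}\label{isos0}
m_{i,\xi}:\bA^{d_\xi}\times\cX'_{w_\nu}\simeq\cX'_{w_{\xi+\nu}}.
\end{equation}

\subsubsection{}
Next we turn $\eta$ into a map whose source lies on the special fibre.

\begin{lem}\label{theta}
There is a map $\theta:\Delta'_{w_\la}\to E_{\mu,0}$ whose composite with $E_{\mu,0}\to\bar E_{\mu,0}$ is non-zero.
\end{lem}
\begin{proof}
We have $X_{w_0}\times S=\mL^+G/\mI\subset\mX$. Let $Z=\bA^{d_\la}\times\cX_{w_0}\times S$, let $Z^*$ be its part over $S^*$, and let $f:Z\to\mX$ be the restriction of $m_{1,\la}$. This map is affine and injective on geometric points. By \eqref{isos} and \eqref{isos0} there is an exact sequence
\[
0\to\Delta'_{w_\la}\to E_{\la,0}\to f_!\one_Z[\dim Z]\to0.
\]
Let $\theta$ be the first map followed by the map $E_{\la,0}\to E_{\mu,0}$ induced by $\eta$.

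For $A$ perverse on $\Gr$, let $\Phi(A)$ be the extension by zero of $A\boxtimes\one_{X_{w_0}\times S^*}[\ell(w_0)+1]$ to $\mX$. The functor $\Phi$ is exact, and $\Phi(\Delta_\xi)=\bar E_{\xi,0}$. The image of $\eta$ maps onto $\IC_\la$. So it suffices to show that the natural map $E_{\la,0}\to\Phi(\IC_\la)$ does not kill $\Delta'_{w_\la}$.

If it did, it would factor through $f_!\one_Z[\dim Z]$. Its pullback by $f$ is an isomorphism. So we would obtain a retraction of $\one_{Z^*}\subset\one_Z$, which is impossible because $Z$ is connected.
\end{proof}

Put $d=d_\mu$. Let $c:\bar Y_{\mu,0}\to\bA^d$ be the first coordinate of $m_{1,\mu}^{-1}$. For $\mathbf n=(n_1,\dots,n_d)\in\mathbb Z_{\ge0}^d$ consider the affine morphism
\[
\gamma:\bar Y_{\mu,0}\to\bA^d\times\mX,\qquad y\mapsto(r^{\mathbf n}c(y),y),
\]
where $r^{\mathbf n}c=(r^{n_1}c_1,\dots,r^{n_d}c_d)$. Let $\iota:\mX\to\bA^d\times\mX$ be the zero section. Apply Proposition \ref{contract} to one coordinate at a time. For a suitable $\mathbf n$, which we now fix, we obtain a map
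\[
\tilde\theta:\iota_*\Delta'_{w_\la}\to\gamma_!E_{\mu,0}\qquad\text{with}\qquad\pr_{\mX!}\tilde\theta=\theta.
\]
Let $M$ be the image of $\tilde\theta$, and let $\bar M$ be the image of $M$ in $\gamma_!\bar E_{\mu,0}$. By Lemma \ref{theta}, $\bar M$ is a non-zero quotient of $\iota_*\Delta'_{w_\la}$.

\subsubsection{}
We now extend the composite isomorphism in \eqref{isos}, for $\xi=\mu$, to an affine morphism over all of $S$. Choose an integer $h$ and a coweight $\nu$ such that
\[
\langle\alpha,\mu\rangle\le h,\qquad\langle\alpha,\nu\rangle\ge h+\max_in_i\qquad\text{for all }\alpha>0.
\]
Then $\nu-\mu$ and $\kappa=\nu-\mu+\la$ are dominant, and $\kappa<\nu$.

For $m\ge h$, the element $t_2^m=(t_1-[r])^m$ is divisible by $[r]^{m-h}$ modulo $t_1^h$. Conjugation by $t_2^\nu$ multiplies the argument of $x_\alpha$ by $t_2^{\langle\alpha,\nu\rangle}$. Hence there is a morphism $v:\bA^d\times S\to\mL^+U$ such that $v(0)=1$ and
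\begin{equation}\label{cong}
v(c)\equiv t_2^\nu\,u_{1,\mu}(r^{-\mathbf n}c)\,t_2^{-\nu}\pmod{t_1^h}\qquad\text{over }S^*.
\end{equation}
Define a morphism $\psi:\bA^{d_\nu}\times\bA^d\times S\to\bA^d$ by
\[
u_{2,\nu}(b)\,v(c)\in u_{1,\mu}(\psi(b,c))\cdot t_1^\mu U(\mO_R)t_1^{-\mu}.
\]
Put $g(b,c)=t_1^{-\mu}\,u_{1,\mu}(\psi(b,c))^{-1}\,u_{2,\nu}(b)\,t_2^\nu\in\mL G$, and
\[
a:\bA^{d_\nu}\times\bA^d\times\mX\to\bA^d\times\mX,\qquad(b,c,x)\mapsto(\psi(b,c),\,g(b,c)x).
\]
This is an automorphism of the source followed by a base change of a map of affine spaces over $S$. So $a$ is affine. By construction,
\begin{equation}\label{comm}
m_{1,\mu}(a(b,c,x))=m_{2,\nu}(b,x).
\end{equation}

Let $y\in\bar Y_{\mu,0}$. The component of $m_{2,\nu}(b,y)$ in $\Gr$ is represented by
\[
u_{2,\nu}(b)\cdot t_2^\nu\,u_{1,\mu}(c(y))\,t_2^{-\nu}\cdot t_1^\mu.
\]
The group $t_1^\mu U(\mO_R)t_1^{-\mu}$ contains all elements of $U(\mO_R)$ that are trivial modulo $t_1^h$. So by \eqref{cong}, this point of $\cX_\mu$ has coordinate $\psi(b,r^{\mathbf n}c(y))$. Together with \eqref{comm}, this shows that $a\circ(\mathrm{id}\times\gamma)$ is the isomorphism
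\[
\bA^{d_\nu}\times\bar Y_{\mu,0}\simeq\bA^d\times\bar Y_{0,\nu}
\]
of \eqref{isos}. It also identifies $\bA^{d_\nu}\times Y_{\mu,0}$ with $\bA^d\times Y_{0,\nu}$.

\subsubsection{}
The functor $\Psi(A)=a_!(\one_{\bA^{d_\nu}}[d_\nu]\boxtimes A)$ is t-exact. We have just seen that it carries $\gamma_!E_{\mu,0}\to\gamma_!\bar E_{\mu,0}$ to
\[
\one_{\bA^d}[d]\boxtimes\big(E_{0,\nu}\to\bar E_{0,\nu}\big).
\]
By Lemma \ref{sub}, $\Psi(M)=\one_{\bA^d}[d]\boxtimes N$ for a subobject $N\subset E_{0,\nu}$. Then $\Psi(\bar M)=\one_{\bA^d}[d]\boxtimes\bar N$, where $\bar N$ is the image of $N$ in $\bar E_{0,\nu}$.

We bound the support of $N$ from above. The sheaf $M$ is supported on $\{0\}\times X'_{w_\la}$. For $r=0$ and $c=0$ we have $g(b,0)\in U(\mO_R)t^{\nu-\mu}$, since $v(0)=1$. Moreover $K't^{\nu-\mu}\Gr'_{\le\la}\subset\Gr'_{\le\kappa}$. So $N$ is supported on $X'_{w_\kappa}$.

We bound the support of $\bar N$ from below. The sheaf $\bar M$ is non-zero on $\{0\}\times\cX'_{w_\la}$. By \eqref{comm} and \eqref{isos0}, the complex $(m_{1,\mu})_!\Psi(\bar M)$ is non-zero at the generic point of $X'_{w_{\nu+\la}}$. Here the boundary of $X'_{w_\la}$ does not contribute, for dimension reasons. Therefore
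\[
d+\dim\operatorname{Supp}\bar N\ \ge\ \ell(w_{\nu+\la})\ =\ d+\ell(w_\kappa).
\]
So $\bar N$ is non-zero on $\cX'_{w_\kappa}$.

Finally, $\mL^+U$ preserves $Y_{0,\nu}$, and the cell $\cX'_{w_\kappa}$ is parametrized by a product of elements $x_\alpha([u]t_2^j)$ of this group. By Corollary \ref{inv}(2), $N$ is constant on this cell. By adjunction there is a map $\Delta'_{w_\kappa}\to N$ whose composite with $N\to\bar N$ is non-zero. This contradicts Corollary \ref{dies}, and completes the proofs of Proposition \ref{key} and Theorem \ref{main}.

\section{Applications}\label{app}
In this section we prove the corollaries stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:model}]
The conclusion says that $R$ is $F$-nilpotent. By \cite[\S1.1 and \S2]{CL}, this is equivalent to $\varphi$-rationality of the perfection of $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sheaves}]
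(1) In the Grothendieck group, $[\one_{X_w}]=\sum_{v\le w}[\one_{\cX_v}]$. The M\"obius function of the Bruhat order is $(-1)^{\ell(w)-\ell(v)}$ \cite[\S2.7]{BB}. So $[\Delta_w]=\sum_{v\le w}[\bC_v]$, and $\bC_v=\IC_v$ by Theorem \ref{main}.

(2) The stabilizers of $L^+G$ on $\Gr$ are connected \cite[\S2.1]{Zh}. So the simple objects are the $\IC_\mu$, which are constant by Theorem \ref{main}. Write $\varpi^\la=s_1\cdots s_n\omega$, with $n=d_\la$ and $\omega$ of length zero. The scheme
\[
P_{s_1}\times^I\cdots\times^IP_{s_n}\times^I\omega\Gr_{\le\mu}
\]
maps onto both $\Gr_{\le\la}\tilde\times\Gr_{\le\mu}$ and $\Gr_{\le\la+\mu}$. Each map is a composite of proper surjections whose fibres are points or projective lines. So each takes the constant sheaf to the constant sheaf, and $\IC_\la\star\IC_\mu\simeq\IC_{\la+\mu}$. By induction on the length, convolution preserves perversity.

Taking $\mu=0$ also gives $R\Gamma(\Gr,\IC_\la)=\bF_p[d_\la]$. The parity of $d_\la$ is constant on each connected component of $\Gr$. Hence all connecting maps in cohomology vanish, and total cohomology is exact. It is faithful because it kills no simple object.
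\end{proof}

\appendix
\section{Generalities on perverse $\bF_p$-sheaves}\label{gen}
In this appendix schemes are separated and perfectly of finite type over $k$, except in Theorem \ref{quoted}(3) and in the limit argument of \S\ref{shrink}. Their \'etale sites agree with those of their models \cite[Proposition A.5]{Zh}.

\subsection{Recollections}
We use Gabber's perverse t-structure \cite{Gab}; see also \cite[\S2]{Ca}. Perverse sheaves have finite length, and the simple ones are the intermediate extensions of shifted simple local systems. We also use base change for $f_!$, together with the formulas $R\Gamma(\bP^1,\bF_p)=\bF_p$ and $R\Gamma_c(\bA^1,\bF_p)=0$ over an algebraically closed field.

\begin{thm}\label{quoted}
\begin{enumerate}
\item \cite[Lemma 5.2]{BBLSZ} If $f$ is perfectly smooth of relative dimension $n$, then $f^*[n]$ is t-exact.
\item \cite[Theorem 5.3]{BBLSZ} If $f$ is affine, then $f_!$ is t-exact.
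\item \cite[Theorems 1.8 and 1.12]{BM} Let $R_1\to R_2$ be a ring map that carries an ideal $J$ isomorphically onto an ideal of $R_2$. If a constructible complex $A$ on $\Spec R_1$ vanishes on $\Spec R_1/J$, then $R\Gamma(\Spec R_1,A)\simeq R\Gamma(\Spec R_2,A)$.
\end{enumerate}
\end{thm}

The next two statements are familiar (compare \cite[\S\S2--3]{Ca}). We include the short proofs.

\begin{lem}\label{sub}
Let $D$ be perverse on $X$. Every subobject of $\one_{\bA^n}[n]\boxtimes D$ has the form $\one_{\bA^n}[n]\boxtimes N$ with $N\subset D$.
\end{lem}
\begin{proof}
We may assume $n=1$. Let $A=\one_{\bA^1}[1]\boxtimes D$. Translations of $\bA^1$ permute the finitely many supports of the composition factors of $A$. So each of these supports dominates $\bA^1$. Let $i:X\to\bA^1\times X$ be a general fibre and $j$ its complement. For every composition factor $Q$ we have $i^*Q\ne0$. The sheaf $j_!j^*Q$ is perverse and maps onto $Q$, so $i^*Q[-1]$ is perverse.

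Thus $i^*[-1]$ is exact and faithful on the subquotients of $A$, and hence injective on its subobjects. For $M\subset A$ put $N=i^*M[-1]\subset D$. Then $M$ and $\one_{\bA^1}[1]\boxtimes N$ have the same image under this functor.
\end{proof}

\begin{cor}\label{inv}
\begin{enumerate}
\item Shifted pullback along an \'etale locally trivial bundle of flag varieties preserves intermediate extensions.
\item Let $a:\bA^n\times X\to X$ be a family of automorphisms with $a(0,x)=x$. If $A$ is perverse and $a^*A\simeq\pr_X^*A$, then the same holds for every subquotient of $A$. In particular, subquotients become constant after pullback along each map $u\mapsto a(u,x)$.
\end{enumerate}
\end{cor}
\begin{proof}
Being an intermediate extension is an \'etale local condition \cite[Lemma 2.7]{Ca}. So (1) reduces to a projection $\bA^n\times X\to X$, where it follows from the lemma. For (2), let $N$ be a subquotient. The lemma gives $a^*N\simeq\pr_X^*N'$ for some $N'$, and restriction to $u=0$ gives $N'\simeq N$.
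\end{proof}

\subsection{Fibrations in projective lines}\label{loc}
Let $X$ be a scheme or an ind-scheme. Let $\bar Z\subset X\times X$ be a closed equivalence relation whose projections $p_1,p_2$ are \'etale locally trivial $\bP^1$-bundles. Let $Z\subset\bar Z$ be the complement of the diagonal. Put
\[
\bar RA=p_{2*}p_1^*A,\qquad RA=(p_2|_Z)_!(p_1|_Z)^*A[1].
\]
The functor $R$ is t-exact by Theorem \ref{quoted}. Restriction to the diagonal gives a natural distinguished triangle
\[
\bar RA\to A\xrightarrow{\ \epsilon_A\ }RA.
\]

\begin{lem}\label{ess}
Let $A$ be perverse. Then $R$ kills the kernel and the cokernel of $\epsilon_A$. If $\epsilon_A$ is injective, then $A$ and $RA$ have the same socle.
\end{lem}
\begin{proof}
Let $C\simeq\bP^1$ be the equivalence class of a geometric point $x$. The stalks of $\bar RA$ and $RA$ at $x$ are $R\Gamma(C,A)$ and $R\Gamma_c(C-\{x\},A)[1]$. By base change, $\bar RA|_C$ is the constant complex with value $R\Gamma(C,A)$. Its map to $A|_C$ is an isomorphism on cohomology. It follows that $R\bar RA=0$ and $\bar RRA=0$. So both $R(\epsilon_A)$ and $\epsilon_{RA}$ are isomorphisms.

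The first isomorphism gives the first assertion. The second shows, by naturality of $\epsilon$, that $R$ kills no non-zero subobject of $RA$. A subobject of $RA$ that meets $A$ trivially embeds in the cokernel of $\epsilon_A$, and is therefore zero.
\end{proof}

\subsection{Contraction to the zero section}\label{shrink}
Let $X$ be a scheme over the line $S$ with coordinate $r$. Let $\pr:\bA^1\times X\to X$ be the projection and $\iota$ its zero section. Put $\sigma_n(c,x)=(r^nc,x)$, so that $\pr\circ\sigma_n=\pr$.

\begin{prop}\label{contract}
Let $M$ be a complex on $X$ supported on $r=0$. Let $A$ be a complex on $\bA^1\times X$ whose restriction to $r=0$ vanishes. For every map $\theta:M\to\pr_!A$ there are $n\ge0$ and $\tilde\theta:\iota_*M\to\sigma_{n!}A$ with $\pr_!\tilde\theta=\theta$.
\end{prop}
\begin{proof}
Let $q:\bP^1\times X\to X$ be the projection, and let $A_n$ be the extension by zero of $\sigma_{n!}A$. Since $q_*A_n=\pr_!A$, the map $\theta$ has an adjoint $\theta_n:q^*M\to A_n$. Let $V=(\bP^1-\{0\})\times X$, with coordinate $v=1/c$. If $\theta_n|_V=0$, then $\theta_n$ factors through $q^*M\to\iota_*M$, and this gives $\tilde\theta$.

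Let $\tau:V\to V$ be the map $v\mapsto rv$. We claim that $\theta_n|_V=(\tau^n)^*(\theta_0|_V)$. Let $\Gamma\subset\bP^1\times\bP^1\times X$ be defined by the bihomogeneous form of the equation $c'=r^nc$. Its two projections $q_0,q_n$ to $\bP^1\times X$ are proper, and they are isomorphisms over $r\ne0$. So $q_0^*A_0=q_n^*A_n$, and the direct images of this complex under $q_0$ and $q_n$ are $A_0$ and $A_n$. The maps $q_0^*\theta_0$ and $q_n^*\theta_n$ are both adjoint to $\theta$, and hence equal. Pulling back along $(\tau^n,\mathrm{id}):V\to\Gamma$ proves the claim.

Let $V_\infty=\varprojlim(\cdots\xrightarrow{\tau}V\xrightarrow{\tau}V)$. By constructibility, it suffices to show that $\theta_0$ vanishes on $V_\infty$. Its source is supported on $r=0$. So it is enough to show that the pullback of $A_0$ to $V_\infty$ has no local cohomology along $r=0$.

Let $\Spec R\to X$ be \'etale. Over it, $V_\infty$ is the spectrum of
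\[
R_\infty=R\oplus J,\qquad J=\ker\big(R[1/r][v^{1/p^\infty}]\to R[1/r]\big).
\]
Since $J=rJ$, the fibres of $V_\infty$ and $X$ at $r=0$ coincide. So these schemes $\Spec R_\infty$ suffice to compute the local cohomology sheaves. The map $R_\infty\to R_\infty[1/r]$ carries $J$ isomorphically onto an ideal, and $A_0$ vanishes on $v=0$. By Theorem \ref{quoted}(3),
\[
R\Gamma(\Spec R_\infty,A_0)\simeq R\Gamma(\Spec R_\infty[1/r],A_0),
\]
which is the required vanishing.
\end{proof}

\end{document}
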